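\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The Penrose inequality for metrics with arbitrary singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp Penrose inequality in every dimension $n\ge3$ with no assumption on the size of the singular set or on the behavior of the metric near it. The singular set contributes one additive term. This proves Bray's conjecture that the ADM mass is at least the mass of the black holes plus the mass of the zero area singularities. We also prove a rigidity theorem for singular sets of negative mass, again without any regularity assumption. The proofs combine convex duality for the momentum constraint with the recent spacetime Penrose inequality.
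\end{abstract}
\maketitle

\section{Introduction}

The positive mass theorem \cite{SY79,Wi} and the Riemannian Penrose inequality \cite{HI,Br01,BL} bound from below the mass of an asymptotically flat manifold of nonnegative scalar curvature. Both are now available in all dimensions \cite{BW,BZ}.

Much work has gone into allowing a singular set, off which the scalar curvature is nonnegative. Corners with a mean curvature condition are treated in \cite{Mi,MM,LM}. Positivity of mass for Lipschitz metrics with small singular sets is proved in \cite{Le13,JSZ}, and Zhang \cite{Zh} proved the Penrose inequality and its rigidity for such metrics when $n\le7$. Khuri--Wang--Wang \cite{KWW} proved positivity of mass for $L^\infty$ metrics whose singular set has codimension greater than $3-2/n$.

The hypotheses in these results prevent the singular set from carrying negative mass. In general it can, as the Schwarzschild metric of negative mass shows. Bray therefore proposed to assign a mass to a singularity, and conjectured that this mass should simply be added to the mass of the black holes \cite[Conjecture 37]{BJ}. The literature we know of treats only the case without black holes: see \cite{Ro} for one singularity in dimension three, and \cite{BJ,Br11} for results conditional on a conformal conjecture, which is studied in \cite{Ku}. We prove the inequality with black holes, for singular sets of any kind, and we study the case of equality.

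Throughout, $n\ge3$, $\omega=|S^{n-1}|$, and
\[
s=\frac{n-2}2,\qquad a=\frac n{n-2},\qquad q=\frac{2(n-1)}n,\qquad \mm(A)=\frac12\Big(\frac A\omega\Big)^{\frac{n-2}{n-1}}.
\]
The exponents $q$ and $a+1$ are conjugate. An end is asymptotically flat if $g-g_{\rm Euc}=O_2(r^{-\tau})$ with $s<\tau<n-2$ and $R_g$ is integrable there. An \emph{exterior} is a connected oriented Riemannian manifold $D$ with smooth compact nonempty boundary $\Sigma$, which is the union of a compact set and one asymptotically flat end. The normal $\nu$ points into $D$, and $H=\dv_\Sigma\nu$. Put
\begin{equation}\label{cost}
\mathcal C(\Sigma)=\frac1{2(n-1)^2}\Big(\frac1\omega\int_\Sigma H_+^q\Big)^{2/q}.
\end{equation}

Let $(M,g)$ be a connected oriented smooth Riemannian manifold with a distinguished asymptotically flat end, whose complement is not relatively compact. We do not assume completeness. We think of $M$ as the regular part of a space from which the horizons and the singular set have been removed. Using the exteriors $D\subset M$ of the distinguished end, define
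\[
A(M)=\inf_D|\partial D|,\qquad \mu(M)=\inf_{\{D_i\}}\liminf_{i\to\infty}\mathcal C(\partial D_i),
\]
where $\{D_i\}$ ranges over the sequences that eventually contain each compact subset of $M$. The number $\mu$ depends only on the geometry arbitrarily near the removed set, and a smooth minimal boundary contributes nothing to it. Our main theorem is:

\begin{theorem}\label{main}
If $R_g\ge0$ on $M$, then the ADM mass $m$ satisfies
\begin{equation}\label{ineq}
m\ge\mm(A(M))-\mu(M).
\end{equation}
Suppose that equality holds and $\mu(M)>0$.
\begin{enumerate}
\item If $m\ne0$ or $n$ is odd, then a neighborhood of infinity is isometric to a neighborhood of infinity in the Schwarzschild manifold of mass $m$.
\item If $A(M)=0$, so that $m<0$, then $M$ is everywhere locally isometric to that Schwarzschild manifold, and the two are isometric after a closed set of measure zero is removed from each.
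\end{enumerate}
\end{theorem}

\begin{remark}
Equality holds on the region outside any symmetric sphere of a Schwarzschild exterior of any mass, and on the whole Schwarzschild manifold of negative mass. For a smooth metric, the tube of radius $\eps$ about a submanifold of codimension $d\ge2$ has $\int H_+^q\sim\eps^{d-3+2/n}$, which is the threshold of \cite{KWW}. Theorem \ref{main} does not contain \cite{Zh}, where Lipschitz regularity is used to cross larger sets.
\end{remark}

Now let $\overline M$ be connected and oriented, with one asymptotically flat end and compact boundary $S\cup Z$, and let $g$ be smooth on $\overline M\setminus Z$. Following \cite{BJ,Br11}, $Z$ consists of \emph{zero area singularities} if $|Z_i|\to0$ whenever hypersurfaces $Z_i$ converge to $Z$ in $C^1$. Let $\varphi_i$ be harmonic outside $Z_i$, with $\varphi_i=0$ on $Z_i$, $\partial_\nu\varphi_i=0$ on $S$, and $\varphi_i\to1$ at infinity. The mass of $Z$ is
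\[
m_{\rm ZAS}(Z)=-\inf_{\{Z_i\}}\liminf_{i\to\infty}\frac2{(n-2)^2}\Big(\frac1\omega\int_{Z_i}|\nabla\varphi_i|^q\Big)^{2/q}.
\]
It depends only on the geometry near $Z$ \cite{BJ}.

\begin{theorem}\label{zas}
Suppose that $R_g\ge0$, that $Z$ consists of zero area singularities, and that $S$ is minimal and has least area in its homology class in $\overline M\setminus Z$. Then
\[
m\ge\mm(|S|)+m_{\rm ZAS}(Z).
\]
If equality holds and $m_{\rm ZAS}(Z)<0$, then Theorem \ref{main}(1) holds for the interior of $\overline M$, and so does (2) when $S=\emptyset$.
\end{theorem}

\begin{remark}
For $n=3$ the inequality is \cite[Conjecture 37]{BJ}, and the rigidity statement addresses the equality question raised in \cite{BJ}. We do not treat equality when the singular set has zero mass. We do not describe the compact part of $M$ when $A(M)>0$, nor the null sets in (2).
\end{remark}

\begin{remark}
We use the spacetime Penrose inequality from the preprint \cite{OA} as a black box; it is stated as Theorem \ref{SPI}. When $A(M)=0$ or $S=\emptyset$, we only need nonnegativity of the energy for data with trapped boundary, which for $n\le7$ is in \cite{LLU}.
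\end{remark}

To prove the inequality, we keep the metric and add a second fundamental form that traps a hypersurface around the singular set. The model is the Painlev\'e--Gullstrand slicing of Schwarzschild. Finding this tensor is a convex problem, like limit analysis in plasticity \cite{Te}. The dual variable is a vector field $Y$ whose strain lies in a cone, and the sharp constant comes from $\dv(|Y|^aY)\ge0$. For gradient fields this is the $p$-subharmonicity of $2$-convex functions found by Trudinger--Wang \cite{TW}. The same cone appears in \cite{Do}, and untrapped boundaries are treated by fill-ins in \cite{EKM}.

In the case of equality, nothing is known near the singular set, so we work near infinity. There we show that the dual field is smooth. A first variation, in the spirit of \cite{Co}, produces a static potential and ties it to $Y$. The resulting overdetermined system forces spherical symmetry.

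\textbf{Organization:} In Section 2 we prove the duality theorem. In Section 3 we deduce the inequalities. In Section 4 we prove the rigidity statements.

\section{A duality theorem}

For symmetric $2$-tensors put
\[
\pi(k)=(\tr k)g-k,\qquad \sigma(k,k')=\ip{\pi(k)}{k'},\qquad \sigma(k)=\sigma(k,k).
\]
The form $\sigma$ is Lorentzian, with future cone $\Gamma=\{\tr k\ge|k|\}$. Hence $\pi(\Gamma)$ is the dual cone of $\Gamma$, and $\sqrt\sigma$ is concave and superadditive on $\Gamma$. For a unit vector $e$, the tensor $k_e=g-\frac n2e\otimes e$ is null, $\pi(k_e)=s(g+a\,e\otimes e)$, and
\begin{equation}\label{ray}
\dist(k,\R k_e)^2\le C|k|\,\sigma(k_e,k)\qquad(k\in\Gamma).
\end{equation}

For a vector field $Y$, let $EY=\frac12\mathcal L_Yg$, $e=Y/|Y|$ and $d(Y)=\dist(EY,\Gamma)$. In coordinates we always use the covariant components of $Y$. For a function $f$ of $z=|Y|$,
\begin{equation}\label{chain}
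\dv(fY)=\Big(f-\frac{zf'}a\Big)\tr EY+\frac{zf'}{as}\,\sigma(k_e,EY).
\end{equation}
In particular $X_T(Y)=\min(|Y|,T)^aY$ satisfies
\begin{equation}\label{XT}
\dv X_T(Y)\ge-CT^ad(Y).
\end{equation}

\begin{definition}
A vector field is \emph{expanding} if it is an $L^1_{\rm loc}$ limit of smooth fields $Y_j$ with $d(Y_j)\to0$ in $L^1_{\rm loc}$. On an exterior, the sequence is \emph{admissible} if these convergences hold up to $\Sigma$ and $\int_\Sigma\ip{Y_j}\nu_-\to0$.
\end{definition}

Let $D_r$ be the part of $D$ inside the coordinate sphere $S_r$. Let $\chi_r=\chi(|x|/r)$, where $\chi$ decreases from $1$ on $[0,1]$ to $0$ on $[2,\infty)$. Define
\[
L(r)=r^s\fint_{S_r}Y\cdot\partial_r,\qquad F(r)=-\int|Y|^a\ip Y{\nabla\chi_r},
\]
where $L$ is computed in the Euclidean metric. Let $\mathcal X$ be the set of expanding fields on $\{r>r_0/2\}$ with
\begin{equation}\label{X}
\fint_{r<|x|<2r}|Y|\le C_0r^{-s},\qquad L(r)\le1+C_0r^{-\tau}.
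\end{equation}
The large constants $r_0,C_0$ depend only on $n$ and the decay of the metric.

Let $\psi\ge0$ be smooth and compactly supported in the interior of $D$, and let $\Lambda\ge\sqrt{n\max\psi}$. Set $\Phi=0$ off $\operatorname{supp}\psi$, and on $\operatorname{supp}\psi$ set
\[
\Phi(x,k')=\min\{\sigma(k,k'):\ k\in\Gamma,\ \sigma(k)\ge\psi(x),\ |k|\le\Lambda\}.
\]

\begin{theorem}\label{dual}
Let $(D,g)$ be an exterior with $R_g\ge-\lambda\psi$ for some $\lambda<1$. Let $h>H_+$ be continuous on $\Sigma$, and let $B>0$ satisfy $m+B^2/2<\mm(A(D))$. Then there is an admissible sequence $Y_j$, whose limit lies in $\mathcal X$, such that
\[
\liminf_{j\to\infty}\Big(\int_\Sigma h\ip{Y_j}\nu+\int_D\Phi(x,EY_j)\Big)\ge(n-1)\omega B.
\]
\end{theorem}

The function $\psi$ is needed only for rigidity. We use freely the Korn--Poincar\'e inequality, the trace inequality, and the compact embedding in $L^1$ for fields whose strain is a measure \cite{Te}.

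\textbf{Organization of this section:} Subsection 2.1 studies expanding fields. Subsection 2.2 shows that the primal problem has no solution. Subsection 2.3 proves Theorem \ref{dual}.

\subsection{Expanding vector fields}

The strain of an expanding field is a $\Gamma$-valued measure, so $|EY|\le\dv Y$ is locally controlled by $\|Y\|_{L^1}$. We write $\B_r$ for Euclidean balls.

\begin{lemma}\label{RH}
Let $g$ be $C^1$-close to $g_{\rm Euc}$ on $\B_1$, and let $Y$ be expanding. For $p<2a$ we have $\|Y\|_{L^p(\B_{3/4})}\le C_p\|Y\|_{L^1(\B_1)}$. Moreover $P=\dv(|Y|^aY)$ is a nonnegative measure.
\end{lemma}

\begin{proof}
First let $Y$ be smooth. Fix $0\le l<a$ and a cutoff function $\zeta$. Put $f(z)=\min(z,T)^l$ and $G(z)=zf(z)$. By \eqref{chain},
\[
\int\zeta f(|Y|)|EY|\le C\int|\nabla\zeta|G(|Y|)+CT^l\int\zeta\,d(Y).
\]
We adapt Strauss's proof \cite{St} of the Korn--Sobolev inequality. Fix $2n-1$ constant vectors $\xi_i$, any $n$ of which are independent. Since $|\partial_{\xi_i}\ip Y{\xi_i}|\le C(|EY|+|Y|)$, the value of $\zeta G(|\ip Y{\xi_i}|)$ at a point is at most the integral $I_i$ of
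\[
C\zeta f(|Y|)|EY|+C(\zeta+|\nabla\zeta|)G(|Y|)
\]
along the line through that point in the direction $\xi_i$. At each point, at least $n$ of the numbers $|\ip Y{\xi_i}|$ are at least $c|Y|$. Hence
\[
\big(\zeta G(|Y|)\big)^{\frac n{n-1}}\le C\sum_{|\mathcal I|=n}\prod_{i\in\mathcal I}I_i^{\frac1{n-1}}.
\]
Apply the Loomis--Whitney inequality, pass to the limit along the approximating sequence, and let $T\to\infty$. This gives
\[
\big\|\zeta|Y|^{l+1}\big\|_{L^{n/(n-1)}}\le C\int_{\operatorname{supp}\zeta}|Y|^{l+1}.
\]
Finitely many iterations reach every $p<(a+1)n/(n-1)=2a$. Since $a+1<2a$, the last assertion follows from \eqref{XT}.
\end{proof}

Thus $F$ is nondecreasing, and $\mathcal X$ is compact in $L^{a+1}_{\rm loc}$. Compactness persists if the metric varies in a convergent sequence. Put $Y_0=r^{-s}\partial_r$ and
\[
\mathcal Y=\{Y\in\mathcal X:F(r_0)=\omega\}.
\]

\begin{lemma}\label{asym}
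For $Y\in\mathcal X$ there is $c\in[0,1]$ such that $r^sY(r\,\cdot)\to cY_0$ in $L^{a+1}_{\rm loc}(\R^n\setminus\{0\})$ as $r\to\infty$. Hence $F(r)\uparrow\omega c^{a+1}$. On $\mathcal Y$ we have $c=1$ and $P=0$ for $r>2r_0$, and the convergence is uniform over $\mathcal Y$.
\end{lemma}

\begin{proof}
Put $k_0=r^{-n/2}k_\nu$, where $\nu$ is the unit radial field. In the Euclidean metric $\pi(k_0)$ is divergence free, so
\begin{equation}\label{Lmon}
(n-1)\omega\big(L(r')-L(r)\big)=\int_{r<|x|<r'}\sigma(k_0,EY).
\end{equation}
The Euclidean strain lies within $Cr^{-\tau}(|EY|+|Y|/r)$ of the Euclidean cone. Hence $L(r)\le L(r')+Cr^{-\tau}$ for $r<r'$, and $L$ has a limit $c\le1$.

Any limit of the rescalings is expanding on $\R^n\setminus\{0\}$, obeys the first bound in \eqref{X} at all scales, and has $L\equiv c$. By \eqref{Lmon} and \eqref{ray}, its strain is $\lambda k_\nu$ with $\lambda\ge0$. This system has injective symbol, so the limit is smooth. Write it as $y\partial_r+\zeta$, with $\zeta(r)$ a vector field on the unit sphere $(S^{n-1},\gamma)$. The system reads
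\[
y_r=-s\lambda,\qquad \nabla^\gamma y+r^2\zeta_r=0,\qquad \tfrac12\mathcal L_\zeta\gamma=(\lambda-y/r)\gamma.
\]
So $\zeta$ is conformal, and is the sum of a Killing field and $\nabla^\gamma\ip{z(r)}\theta$, where $\theta=x/|x|$. The second equation shows that the Killing field is independent of $r$ and that $y=y_0(r)-r^2\ip{z'}\theta$. The first then gives $ry_0'=-sy_0$ and $r(rz)''=-s(rz)'$. The decay $O(r^{-s})$ at infinity forces $\zeta=0$. Thus the limit is $cY_0$, with $c\ge0$.

For uniformity, let $Y_i\to Y$ in $\mathcal Y$ and $r_i\to\infty$. Almost monotonicity gives $\liminf L_{Y_i}(tr_i)\ge L_Y(r)-Cr^{-\tau}$ for $t>0$ and almost every $r$. The right side tends to $1$, so the same argument applies to $r_i^sY_i(r_i\,\cdot)$.
\end{proof}

\subsection{Trapping the boundary}

\begin{theorem}[{\cite[Section 1.1]{OA}}]\label{SPI}
Let $(D,g)$ be an exterior and $K$ a smooth symmetric tensor, with $g-g_{\rm Euc}=O_6(r^{-\tau})$, $K=O_5(r^{-1-\tau})$, and finite ADM energy and momentum. Suppose that $R_g+\sigma(K)$ is integrable, that
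\[
R_g+\sigma(K)\ge2|\dv\pi(K)|,\qquad H+\tr_\Sigma K\le0,
\]
and that $A(D)>0$. Then $E_{\rm ADM}>|P_{\rm ADM}|$ and $(E_{\rm ADM}^2-|P_{\rm ADM}|^2)^{1/2}\ge\mm(A(D))$.
\end{theorem}

The condition $A(D)>0$ is automatic, because every enclosing hypersurface crosses a fixed tube running from $\Sigma$ to infinity.

In this subsection $g$ is Schwarzschild near infinity, and $r$ is its area radius. For a metric $(1-2m(r)r^{2-n})^{-1}dr^2+r^2\gamma$ and a function $\beta(r)$, put $k^\beta=\beta g+r\beta'\nu\otimes\nu$. Direct computation gives
\begin{equation}\label{sph}
R_g=2(n-1)r^{1-n}m',\qquad\sigma(k^\beta)=(n-1)r^{1-n}(r^n\beta^2)',\qquad\dv\pi(k^\beta)=0.
\end{equation}
The choice $\beta=r^{-n/2}$ gives $k_0$. For $v\in\R^n$ and a skew matrix $Q$, the tensor
\[
w=R^{-n/2}\Big[\Big(\frac Rr\Big)^{n-1}\ip v\theta\,\nu\otimes\nu+\Big(\frac Rr\Big)^n(Q\theta\otimes\nu+\nu\otimes Q\theta)\Big]
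\]
is also divergence free for every such metric. Here $Q\theta$ denotes the tangent vector of length $|Q\theta|$. Let $\mathcal W_\eta$ be the set of these tensors with $|v|,|Q|\le\eta$.

\begin{lemma}\label{primal}
Suppose $R_g\ge0$ near $\Sigma$, $h>H_+$, and $m+B^2/2<\mm(A(D))$. There is $\eta>0$ such that, for all large $R$, there is no triple
\[
k\in L^\infty(D_R;\Gamma),\qquad p\in L^\infty(\Sigma),\qquad w\in\mathcal W_\eta
\]
with $R_g+\sigma(k)\ge0$, $p\ge h$, and
\begin{equation}\label{weak}
\int_{D_R}\sigma(k,EY)+\int_\Sigma p\ip Y\nu=\int_{S_R}\big(B\pi(k_0)+w\big)(\nu,Y)
\end{equation}
for all smooth $Y$ on $D_R$.
\end{lemma}

\begin{proof}
Suppose there is such a triple. We construct data that contradict Theorem \ref{SPI}.

\emph{Extension.} For $r\ge R$ set $\pi(k)=B\pi(k_0)+w$. Extend $g$ smoothly across $\Sigma$, and let $t$ be the signed distance. For small $t<0$ set
\[
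\pi(k)=C_1g+(p_t-C_1)\nu\otimes\nu,\qquad\partial_tp_t+(p_t-C_1)H_t=0,\qquad p_0=p,
\]
where $C_1>\sup p$ and $H_t$ is the mean curvature of the level set. Then $0<p_t\le C_1$, so $k\in\Gamma$ there, since $g$ and $g-\nu\otimes\nu$ lie in $\pi(\Gamma)$. By \eqref{weak}, the extended $\pi(k)$ is weakly divergence free.

Add $C_2\eta R^{-n/2}g$ to $k$, with $C_2=C_2(n)$ large. Now $k\in\Gamma$ everywhere, and $\sigma(k)\ge(R_g)_-+c$ on $D$ and on a thin collar, for some $c>0$.

\emph{Smoothing.} Let $\zeta_\delta$ be a radial mollifier and $\mathcal P$ be parallel transport along short geodesics. Set
\[
k_\delta(x)=\int\zeta_\delta(\dist(x,y))\,\mathcal P_{y\to x}k(y)\,dy.
\]
By concavity, $k_\delta\in\Gamma$ and $\sigma(k_\delta)\ge(R_g)_-+c/2$ on $D_{2R}\cup\{-2\delta\le t\le0\}$ for small $\delta$. We have $\mathcal P_{x\to y}\nabla_x\dist=-\nabla_y\dist$, and the derivatives of $\mathcal P$ are $O(\delta)$. Hence, for $\xi\in T_xD$,
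\[
\dv\pi(k_\delta)(\xi)=-\int\ip{\pi(k)}{\nabla_y(\zeta_\delta\mathcal P_{x\to y}\xi)}\,dy+O(\delta)=O(\delta).
\]
On $\{t=-2\delta\}$ we have $\pi(k_\delta)(\nu,\nu)\ge h-o(1)>H_t$. So this hypersurface is trapped for $K=-k_\delta$. In $\{3R/2\le r\le2R\}$, where $k$ is smooth, interpolate from $k_\delta$ back to $k$. For small $\delta$ the energy condition holds on $\{r\le 2R\}$.

\emph{The end.} For $r\ge2R$ we have $\pi(k)=\pi(k^{\beta_0})+w$, with $\beta_0=Br^{-n/2}+C_2\eta R^{-n/2}$. Replace $\beta_0$ by $\chi_0\beta_0$, where $\chi_0$ decreases from $1$ on $r\le3R$ to $0$ on $r\ge4R$. Since $r^n\beta_0^2$ is increasing, \eqref{sph} gives
\[
\sigma(k)\ge(n-1)(\chi_0^2)'r\beta_0^2-C\eta R^{n-2}r^{2-2n}\qquad(r\ge3R).
\]
Replace the constant $m$ by a function $m(r)$, equal to $m$ for $r\le2R$, with
\[
m'=-\tfrac12(\chi_0^2)'r^n\beta_0^2+C\chi_1\eta R^{n-2}r^{1-n},
\]
where $\chi_1$ increases from $0$ to $1$ on $[2R,3R]$. Keep the components of $k$ in the orthonormal frame. By \eqref{sph}, $R_g+\sigma(k)\ge0$ and $\dv\pi(k)=0$ for $r\ge2R$.

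The new data satisfy $g-g_{\rm Euc}=O(r^{2-n})$ and $k=O(r^{1-n})$, with all derivatives, and $R_g+\sigma(k)=O(r^{2-2n})$. Their energy is at most $m+B^2/2+C\eta$. The metric has only increased, so the least enclosing area is at least $A(D)-o(1)$ as $\delta\to0$. For small $\eta$ this contradicts Theorem \ref{SPI}.
\end{proof}

\subsection{Proof of Theorem \ref{dual}}

\emph{Approximation.} There are metrics
\[
g_j=u_j^{4/(n-2)}\big(\chi_jg+(1-\chi_j)g_{\rm Euc}\big)
\]
that are Schwarzschild near infinity, with $m(g_j)\to m$ and $R_{g_j}\ge-(\lambda+o(1))\psi$. Here $u_j\to1$ uniformly, and smoothly on compact sets, and $|\partial u_j|\le Cr^{-1-\tau}$. This is the standard density construction. One first solves for a conformal factor equal to $1$ on $\Sigma$, as in \cite{SY81}. One then takes, far out, its smoothed minimum with a radial harmonic function of slightly larger mass, as in \cite{Br97}.

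Lemma \ref{primal} applies to $g_j$ for large $j$. Choose $R=R_j\to\infty$ so fast that $\eta^{-1}R^{-s}\to0$.

\emph{Separation.} Let $C_j$ be very large. Consider the triples $(k'+k'',p,w)$, where $k'(x)$ is a competitor in the definition of $\Phi$ (zero off $\operatorname{supp}\psi$), $k''\in\Gamma$, $|\pi(k'')|\le C_j$, $h\le p\le h+C_j$, and $w\in\mathcal W_\eta$. They form a weak-$*$ compact convex set, and none satisfies \eqref{weak}. By the Hahn--Banach theorem there is a smooth $Y$ on $D_R$ for which the left side of \eqref{weak} always exceeds the right side. Minimizing over the triples, we get
\begin{equation}\label{sep}
\int_\Sigma h\ip Y\nu+\int\Phi(x,EY)>(n-1)\omega BL(R)+\eta\mathcal M+C_j\mathcal E,
\end{equation}
where
\[
\mathcal M=\max_{w\in\mathcal W_1}\int_{S_R}w(\nu,Y),\qquad\mathcal E=\int_{D_R}d(Y)+\int_\Sigma\ip Y\nu_-.
\]
For the moment all quantities refer to $g_j$, and $L(R)$ agrees with its Euclidean value up to a factor $1+o(1)$.

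The divergence theorem gives
\begin{equation}\label{mass}
\int_\Sigma|\ip Y\nu|+\int_{D_r}|EY|\le\int_{S_r}\ip Y\nu+C\mathcal E.
\end{equation}
So for large $C_j$ the right side of \eqref{sep} is nonnegative, and if it vanished then so would the left side. Scale $Y$ so that the right side equals $(n-1)\omega B$. Then $L(R)\le1$ and $\mathcal M\le(n-1)\omega B/\eta$. By the choice of $C_j$, we can make $\mathcal E$ smaller than any prescribed function of $R$ and $j$. We omit it in the next step.

\emph{Growth.} For dyadic radii $r=2^{-l}R\ge r_0/8$, put
\[
I(r)=r^s\fint_{r/2<|x|<r}|Y|,\qquad J(r)=r^{-n/2}\int_{D_r}|EY|.
\]
With sums over dyadic $r'\in[r,R]$, we have
\begin{align*}
J(r)&\le CL(r)_++Cr^{-\tau}(I+J)(r),\\
L(r)&\le L(R)+C\sum r'^{-\tau}(I+J)(r'),\\
I(r)&\le C\sum(r/r')^s\big(J(r')+r'^{-\tau}I(r')\big)+C(r/R)^s\mathcal M.
\end{align*}
The first follows from \eqref{mass} and the trace inequality, and the second from \eqref{Lmon}. The third is the Korn--Poincar\'e inequality on a chain of overlapping annuli, since $\mathcal M$ controls the rigid motion on the last one.

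Since $\tau>s$, for large $r_0$ we can absorb the error terms and obtain
\[
I+J\le C\big(1+(r/R)^s\mathcal M\big).
\]
The Korn--Poincar\'e inequality then also bounds $Y$ in $L^1(D_{r_0})$. Now let $j\to\infty$. Since $R^{-s}\mathcal M\to0$, a subsequence converges to a field satisfying \eqref{X}. On compact sets $g_j\to g$ smoothly, so the sequence is admissible for $g$. Finally \eqref{sep} gives the asserted inequality.\qed

\section{The inequality part}

For $h>0$ on $\Sigma$ put
\[
b=b(h)=\frac1{n-1}\Big(\frac1\omega\int_\Sigma h^q\Big)^{1/q}.
\]

\begin{lemma}\label{flux}
If $Y_j\to Y$ is admissible on $D_{2r_0}$, then
\[
\limsup_{j\to\infty}\int_\Sigma h\ip{Y_j}\nu\le(n-1)\omega b+sb\,\big(F(r_0)-\omega\big).
\]
\end{lemma}

\begin{proof}
Let $sbT^a\ge\max h$. For $y\ge0$, Young's inequality gives
\[
hy\le sb\,y\min(y,T)^a+\frac{nb}2\Big(\frac h{(n-1)b}\Big)^q.
\]
By \eqref{XT} and the divergence theorem, with $y_j=\ip{Y_j}\nu_+$,
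\[
\int_\Sigma y_j\min(y_j,T)^a\le\int_\Sigma\ip{X_T(Y_j)}\nu+o(1)\le-\int\ip{X_T(Y_j)}{\nabla\chi_{r_0}}+o(1).
\]
Let $j\to\infty$ and then $T\to\infty$, and use $s+n/2=n-1$.
\end{proof}

\begin{lemma}\label{ext}
Every exterior with $R_g\ge0$ satisfies $m+\mathcal C(\Sigma)\ge\mm(A(D))$.
\end{lemma}

\begin{proof}
Otherwise we can choose $h>H_+$ and $B>b(h)$ with $m+B^2/2<\mm(A(D))$. Apply Theorem \ref{dual} with $\psi=0$. Lemma \ref{asym} gives $F(r_0)\le\omega$, so Lemma \ref{flux} gives $B\le b$, a contradiction.
\end{proof}

\begin{proof}[Proof of the inequalities in Theorems \ref{main} and \ref{zas}]
For Theorem \ref{main}, apply Lemma \ref{ext} to the exteriors $D_i$, and note that $A(D_i)\ge A(M)$.

For Theorem \ref{zas}, let $M$ be the interior of $\overline M$. Adding $Z_i$ to an enclosing hypersurface gives a hypersurface homologous to $S$, and $|Z_i|\to0$. Hence $A(M)=|S|$.

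We may assume that $m_{\rm ZAS}(Z)$ is finite and is attained along $Z_i$. By H\"older's inequality,
\[
\int|\nabla\varphi_i|^2=\int_{Z_i}|\nabla\varphi_i|\to0.
\]
So $\varphi_i\to1$ uniformly outside any neighborhood of $Z$. Let $D_i$ be the exterior bounded by $S\cup Z_i$, and put
\[
u_i=\frac{\varphi_i+\eps_i}{1+\eps_i},\qquad g_i=u_i^{4/(n-2)}g.
\]
Then $R_{g_i}\ge0$ and $m(g_i)\to m$. By the conformal transformation laws,
\[
\int_{\partial D_i}(H_{g_i})_+^q\,dA_{g_i}=\int_{Z_i}\big(Hu_i+(a+1)\partial_\nu u_i\big)_+^q\,dA_g.
\]
So $\mathcal C_{g_i}(\partial D_i)\to-m_{\rm ZAS}(Z)$ if $\eps_i\to0$ fast enough.

Fix a hypersurface $Z'$ near $Z$ of area less than $\delta$. Intersect any exterior in $D_i$ with the region outside $Z'$, where $u_i\to1$ uniformly, and round off the corners. This shows $(1+o(1))A(D_i,g_i)+\delta\ge A(M)$. Now apply Lemma \ref{ext} to $(D_i,g_i)$.
\end{proof}

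\section{The rigidity part}

In the equality case of either theorem, Section 3 provides a number $b>0$, exteriors $D_i$ exhausting $M$, and positive harmonic functions $u_i$ on $D_i$. The $u_i$ tend to $1$ at infinity, and converge to $1$ locally uniformly. For $g_i=u_i^{4/(n-2)}g$ there are $h_i>(H_{g_i})_+$ on $\Sigma_i=\partial D_i$ with
\begin{equation}\label{extremal}
b(h_i)\to b,\qquad\liminf_{i\to\infty}\mm(A(D_i,g_i))\ge m+b^2/2.
\end{equation}
For Theorem \ref{main}, simply $u_i=1$. We use nothing else about the singular set, apart from the hypothesis $A(M)=0$ in Subsection 4.4.

\subsection{Regularity of the dual field}

\begin{lemma}\label{reg}
For each $z_0>0$ there are $\delta,C>0$ with the following property. Let $g$ be smooth on $\B_2$ with $\|g-g_{\rm Euc}\|_{C^2}\le\delta$. Let $Y$ be expanding, with $\|Y-e_0\|_{L^1(\B_2)}\le\delta$ for a constant unit vector $e_0$. Then
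\[
\big|\{x\in\B_1:|Y(x)-e_0|>z_0\}\big|\le CP(\B_2).
\]
If $P=0$, then on $\B_1$ the field $Y$ is smooth, $\|Y\|_{C^{1,1/8}}\le C$, and $EY$ is a multiple of $k_e$.
\end{lemma}

\begin{proof}
Fix $x\in\B_1$. After a quadratic change of coordinates centered at $x$, we have $|g-g_{\rm Euc}|+|y||\partial g|\le C\delta|y|^2$. Let $\bar Y$ be the mean of $Y$ on $\B_r$, and put
\[
\bar e=\bar Y/|\bar Y|,\qquad U(r)=\fint_{\B_r}|Y-\bar Y|+\delta r^2.
\]
Suppose $\frac12\le|\bar Y|\le2$ and $U\le1$. The field $Y-\bar Y+C\delta r\,y$ is expanding on $\B_r$. So Lemma \ref{RH} gives
\[
\Big(\fint_{\B_{3r/4}}|Y-\bar Y|^{a+1}\Big)^{\frac1{a+1}}+r^{1-n}|EY|(\B_{3r/4})\le CU.
\]
By Taylor's formula,
\[
|Y|^aY=|\bar Y|^a\big(\bar Y+s^{-1}\pi(k_{\bar e})(Y-\bar Y)\big)+O\big(|Y-\bar Y|^2+|Y-\bar Y|^{a+1}\big).
\]
Take the divergence and test with a cutoff function. This gives
\[
r^{1-n}\int_{\B_{r/2}}\sigma(k_{\bar e},EY)\le C\Theta,\qquad\Theta=U^2+\delta r^2+r^{1-n}P(\B_r).
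\]
By \eqref{ray}, the Euclidean strain modulo $\R k_{\bar e}$ has mass at most $Cr^{n-1}\sqrt{U\Theta}$ on $\B_{r/2}$.

The symbol of this constant coefficient operator is injective on complex frequencies, since a symmetric product has rank at most $2$ while $k_{\bar e}$ has rank $n$. So its kernel is a finite dimensional space of polynomials, and it satisfies a Poincar\'e inequality in $L^1$ \cite{BDG}. Thus there is a polynomial $p$ of bounded degree with
\begin{equation}\label{poly}
\fint_{\B_{r/2}}|Y-p|\le C\sqrt{U\Theta}.
\end{equation}
It follows that $U(\kappa r)\le C\kappa U(r)+C_\kappa\sqrt{U\Theta}$ for small $\kappa$. Fixing $\kappa$, we obtain for small $U$
\[
U(\kappa r)\le\kappa^{4/5}U(r)+C\big(\delta r^2+r^{1-n}P(\B_r)\big).
\]
If $P(\B_r)\le\delta r^n$ for all $r\le\frac12$, iteration gives $U(r)\le C\delta r^{3/4}$, and the means stay within $C\delta$ of $e_0$. The weak $L^1$ bound for the maximal function of $P$ now proves the first assertion.

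If $P=0$, then the right side of \eqref{poly} is $O(r^{9/8})$ at every point. So $Y\in C^{1,1/8}$ by Campanato's theorem \cite{Ca}. Then \eqref{chain} and \eqref{ray} give $EY=\frac2n(\dv Y)k_e$. Regarded as a linear system for $Y$, this has injective symbol, so Schauder estimates give smoothness.
\end{proof}

By Lemmas \ref{asym} and \ref{reg}, we can fix $r_1\ge4r_0$ so that on $\{r\ge r_1\}$ every $Y\in\mathcal Y$ is smooth, points outward, and satisfies
\begin{equation}\label{N}
EY=N|Y|^ak_e,\qquad N>0,\qquad N\to1\text{ at infinity}.
\end{equation}
We also take $r_1$ so large that the spheres $S_r$, $r\ge r_1$, are strictly mean convex.

\subsection{The static potential}

Choose $B_i\to b$ with $m(g_i)+B_i^2/2<\mm(A(D_i,g_i))$, and apply Theorem \ref{dual} with $\psi=0$. After passing to a subsequence, the resulting fields converge to some $Y\in\mathcal X$. Lemma \ref{flux} gives $F(r_0)\ge\omega$, so $Y\in\mathcal Y$. We fix this $Y$ and its function $N$.

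\begin{lemma}\label{static}
There is a function $V$ on $\{r>r_1\}$ with $0<V\le N$, $V\to1$ at infinity, $\Delta V=0$ and $\nabla^2V=V\Ric$.
\end{lemma}

\begin{proof}
Fix a smooth function $v$, supported in $\{r>r_1\}$, which near infinity is harmonic and asymptotic to $\frac12r^{2-n}$. For $\dot m\in\R$ and a tensor $\dot g\in C_c^\infty(\{r>r_1\})$ put
\begin{gather*}
g_{i,\eps}=(u_i+\eps\dot mv)^{4/(n-2)}(g+\eps\dot g),\\
\mathcal R=DR_g(\dot g)-\tfrac{4(n-1)}{n-2}\dot m\Delta v.
\end{gather*}
We claim that
\begin{equation}\label{claim}
2(n-1)\omega\dot m+\int N\mathcal R_-\ge0.
\end{equation}

Let $\psi\in C_c^\infty(\{r>r_1\})$ be nonnegative, with $\psi>\mathcal R_-$ on the supports of $\dot g$ and $\Delta v$. For small $\eps$ and large $i$, we have $R(g_{i,\eps})\ge-\lambda\eps\psi$ with $\lambda<1$, and the mass is $m(g_i)+\eps\dot m$. The spheres beyond $r_1$ remain mean convex, so truncation at $S_{r_1}$ shows that the least enclosing area does not decrease. By \eqref{extremal}, Theorem \ref{dual} applies with $\eps\psi$ in place of $\psi$ and
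\[
B=\sqrt{b^2-2\eps\dot m}-\eps^2.
\]
Let $Y_{i,j}$ be the admissible sequences. Let $Y^\eps$ be a subsequential limit as $j\to\infty$ and then $i\to\infty$.

\emph{Step 1: $Y^\eps\to Y$.} The competitor $k=\sqrt{\eps\psi}\,g$ shows that $\int\Phi\le C\sqrt\eps$. So the boundary integrals are at least $(n-1)\omega b-C\sqrt\eps$ in the limit. By Lemma \ref{flux}, any limit $Y'$ of $Y^\eps$ as $\eps\to0$ lies in $\mathcal Y$.

On $D_{2r_0}$ the metrics $g_{i,\eps}$ and $g_i$ agree. So Lemma \ref{flux} also applies to the averages of the perturbed and unperturbed sequences, and shows that $(Y+Y')/2\in\mathcal Y$. By \eqref{N}, $EY+EY'$ is null. Hence $Y$ and $Y'$ point in the same direction for $r\ge r_1$. Since $|Y|^aY$ and $|Y'|^aY'$ are divergence free, $|Y'|/|Y|$ is constant along the flow lines. It tends to $1$, so $Y'=Y$ there.

\emph{Step 2: proof of the claim.} Let $\zeta\in C_c^\infty(\{r>r_1\})$, with $0\le\zeta\le1$ and $\zeta=1$ on $\operatorname{supp}\psi$. Choose $z_0$ so that $3z_0<|Y|<1/z_0$ near $\operatorname{supp}\zeta$, and fix $0<c<b$. Let $f(z)=\hat z^{-a}$, where $\hat z$ is the point of $[z_0,1/z_0]$ nearest to $z$. Let $f_1$ be a cutoff function equal to $1$ on $[0,z_0]$ and to $0$ on $[2z_0,\infty)$.

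Write $Y_*=Y_{i,j}$. Where $|Y_*|\ge z_0$, use the competitor
\[
k=\frac cf\,k_e+\frac{\eps\psi f}{n(n-1)c}\,g,\qquad f=f(|Y_*|),
\]
which is allowed if $\Lambda$ was chosen large. Elsewhere use $\sqrt{\eps\psi}\,g$. For large $T$, up to multiples of $d(Y_*)$, we obtain
\begin{equation}\label{Phi}
\Phi\le cs\,\zeta\dv X_T(Y_*)+\Big(\frac{\eps\psi f}{nc}+C\sqrt\eps\,\zeta f_1\Big)\tr EY_*.
\end{equation}

The function $\tilde f(z)=az^a\int_z^\infty f(t)t^{-a-1}dt$ is bounded and satisfies $\tilde f-z\tilde f'/a=f$. Moreover $z\tilde f'$ is $O(z^a)$ and vanishes for large $z$. So by \eqref{chain}, again up to multiples of $d(Y_*)$,
\[
f\tr EY_*=\dv(\tilde fY_*)+O\big(\dv X_T(Y_*)\big).
\]
The same holds for $f_1$, and $\tilde f_1$ vanishes on $[2z_0,\infty)$.

Integrate \eqref{Phi} by parts, and let $j$, $T$ and $i$ tend to infinity, in this order. Put $\Xi=\omega-F(r_0)$ for the field $Y^\eps$. It bounds the total mass of $P$ on $\{r>2r_0\}$. Theorem \ref{dual} and Lemma \ref{flux} give
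\begin{multline*}
(n-1)\omega(B-b)+\big(sb-sc-C\sqrt\eps\big)\Xi\\
\le C\sqrt\eps\,\big|\{|Y^\eps|\le2z_0\}\cap\operatorname{supp}\zeta\big|-\frac\eps{nc}\int\tilde f(|Y^\eps|)\ip{Y^\eps}{\nabla\psi}.
\end{multline*}
By Step 1, Lemma \ref{reg} applies to $Y^\eps$ on finitely many fixed small balls covering $\operatorname{supp}\zeta$. So the measure on the right is at most $C\Xi$, and is absorbed on the left.

Divide by $\eps$ and let $\eps\to0$. By \eqref{chain} and \eqref{N}, $\dv(\tilde fY)=\frac n2N$ on $\operatorname{supp}\psi$. Therefore
\[
-\frac{(n-1)\omega\dot m}b\le\frac1{2c}\int\psi N.
\]
Letting $c\uparrow b$ and $\psi\downarrow\mathcal R_-$ proves \eqref{claim}.

\emph{Step 3.} Apply \eqref{claim} to $(-\dot g,-\dot m)$. It says that the linear functional $\mathcal R\mapsto2(n-1)\omega\dot m$ is well defined and is bounded above by $\int N\mathcal R_+$. By the Hahn--Banach theorem it equals $\int V\mathcal R$ for some $V$ with $0\le V\le N$.

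Taking $\dot m=0$ gives $DR_g^*V=0$, so $V$ is smooth. Taking $\dot m\ne0$ shows $V\not\equiv0$. The scalar curvature is then constant \cite{Co}, hence zero. Thus $\Delta V=0$, $\nabla^2V=V\Ric$ and $V>0$. The bounded harmonic function $V$ has a limit at infinity, and the choice $\dot g=0$ shows that this limit is $1$.
\end{proof}

\begin{lemma}\label{NV}
We have $N=V$. The two-form $\mathcal F=d(Y^\flat/V^2)$ satisfies $\nabla^i(V^3\mathcal F_{ij})=0$.
\end{lemma}

\begin{proof}
For any vector field, commuting derivatives and using the static equations gives
\[
-2V^2\dv\pi(EY/V)_j=\nabla^i(V^3\mathcal F_{ij}).
\]
Put $k=|Y|^ak_e$. Then $\pi(k)$ is the Hessian of the function $s|y|^{a+2}/(a+2)$ at $y=Y$. By the symmetry of third derivatives, $\dv\pi(k)$ is the gradient at $y=Y$ of
\[
y\mapsto|y|^a\sigma(k_{y/|y|},EY).
\]
This function is nonnegative and vanishes at $Y$, so $\dv\pi(k)=0$.

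Let $w=N/V-1\ge0$, so that $EY/V=(1+w)k$. Then $V^2\pi(k)(\nabla w)$ is the divergence of a two-form. It is therefore divergence free, with zero flux through every closed hypersurface. The tensor $\pi(k)$ is positive definite, and $w\to0$ at infinity. If $w\not\equiv0$, then $w>0$ by the strong maximum principle. A small regular level set of $w$ in $\{r>2r_1\}$ is then a closed hypersurface with nonzero flux. This is a contradiction.
\end{proof}

\subsection{Proof of part (1)}

Put $\rho=|Y|^{-1/s}$. The equation $EY=V\rho^{-n/2}k_e$ shows that $Y\rho=V\rho^{-s}$, and that $Y^\flat/|Y|^2$ and $\rho^{-2}(g-e\otimes e)$ are invariant under the flow of $Y$. So near infinity, in flow coordinates,
\begin{equation}\label{form}
Y=\partial_t,\qquad g=\rho^{-2s}(dt+\alpha)^2+\rho^2\gamma,\qquad V=\rho^s\rho_t.
\end{equation}
Here $\gamma$ and $\alpha$ are a metric and a one-form on $S^{n-1}$, independent of $t$.

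By elliptic regularity for the static equations and for $Y$, the rescalings of $(g,V,Y)$ converge smoothly to $(g_{\rm Euc},1,Y_0)$, and $V-1=O(r^{2-n})$. Hence $\gamma$ is the unit round metric, and $\rho\sim(nt/2)^{2/n}$ with all derivatives. We shift $t$ by a function on the sphere so that $\alpha$ is co-closed.

Below, $d$, $\nabla$ and $\Delta_\gamma$ act on the sphere. Put
\[
\cD=\nabla-\alpha\partial_t,\qquad\Omega=d\alpha,\qquad W=\rho^{n-1},\qquad\kappa=\frac{n-1}4.
\]
Let $\overline W=\bar\rho^{\,n-1}$ be the spherical mean of $W$, and let $u=W-\overline W$. An estimate $O(\bar\rho^{\,p})$ includes all derivatives with respect to $\nabla$ and $t\partial_t$. Note that $W_t=(n-1)V\rho^s$. The equation $\Delta V=0$ reads
\begin{equation}\label{lap}
\partial_t(\rho^{3n/2-2}V_t)+\cD^A(\rho^{n/2-2}\cD_AV)=0.
\end{equation}

\emph{Step 1: $\alpha$ is a Killing form.} Since $Y^\flat/V^2=(n-1)^2W_t^{-2}(dt+\alpha)$, the spherical components of the equation in Lemma \ref{NV} are
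\[
\partial_t\big(\rho^{3n/2-4}V^3\cD_AW_t^{-2}\big)=\cD^B\big(\rho^{n/2-4}V^3W_t^{-2}\Omega_{BA}\big).
\]
By \eqref{form}, this says that $\rho^{-1}\cD_AW_t-\kappa\cD^B(\rho^{-2}\Omega_{BA})$ is independent of $t$.

We have $\partial_t\cD\rho^{n/2}=\frac n2\cD V=O(\rho^{-2s})$. So $\cD\log\rho=o(\rho^{-s})$, and hence $\cD W_t\to0$. The expression above therefore vanishes:
\begin{equation}\label{max}
\cD W_t=\kappa\rho^{-1}j+2\kappa\,\Omega(\cD\rho^{-1},\cdot),\qquad j_A=\nabla^B\Omega_{BA}.
\end{equation}
Since $\rho W_{tt}\to(n-1)s$, the exact forms $\bar\rho\,dW_t$ converge to $\kappa(j+2(n-2)\alpha)$. This form is also co-closed, so it is zero. By the Bochner formula, $\alpha$ is Killing. Write $\alpha=Q\theta$ with $Q$ skew.

With $G=W_{tt}-(n-1)s/\rho$, equation \eqref{max} becomes
\begin{equation}\label{key}
dW_t=G\alpha+2\kappa\,\Omega(d\rho^{-1},\cdot)+2\kappa(\rho^{-1})_t\,d|\alpha|^2.
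\end{equation}

\emph{Step 2: an expansion.} Suppose $u=O(\bar\rho^{\,p})$ with $p\le n-1$. Then $dG$ and $d\rho^{-1}$ are $O(\bar\rho^{\,p-n})$. Pairing \eqref{key} with $\alpha$ and integrating over the sphere shows that $G\alpha=O(\bar\rho^{\,p-n})$ as well. Hence
\begin{equation}\label{iter}
du_t=2\kappa(\bar\rho^{\,-1})_t\,d|\alpha|^2+O(\bar\rho^{\,p-n}).
\end{equation}
Use this with $p=n-1$, $p=n/2-1$ and $p=0$ in turn, integrating in $t\sim\frac2n\bar\rho^{\,n/2}$. We get
\[
u=c(\theta)+2\kappa\bar\rho^{\,-1}\big(|\alpha|^2+\mathrm{const}\big)+O(\bar\rho^{\,-n/2}),
\]
where $c$ has mean zero. Then $dV=-\frac s{n-1}\bar\rho^{\,1-n}dc+O(\bar\rho^{\,-n})$, and \eqref{lap} gives $\Delta_\gamma c+(n-1)c=0$. So $c=\ip\xi\theta$ for some $\xi\in\R^n$.

\emph{Step 3: $\alpha=0$.} Suppose $Q\ne0$. The expansion gives
\[
G=G_1(t)+sc\,\bar\rho^{\,-n}+2\kappa n|\alpha|^2\bar\rho^{\,-n-1}+o(\bar\rho^{\,-n-1}).
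\]
We also have $\Omega(dc,\cdot)=2d\ip{Q\xi}\theta-2c\alpha$ and $\Omega(d|\alpha|^2,\cdot)=-4(Q^3\theta+|\alpha|^2\alpha)$. So \eqref{key} says that
\[
G_1\alpha+(s+1)\bar\rho^{\,-n}c\alpha+2\kappa\bar\rho^{\,-n-1}\big((n+2)|\alpha|^2\alpha+2Q^3\theta\big)
\]
is exact up to $o(\bar\rho^{\,-n-1})$.

Only the term $c\alpha$ is odd under the antipodal map, so $d(c\alpha)=0$. If $c\ne0$, this forces $Q\theta$ to be parallel to $\xi$ on $\{c=0\}$. Then $\alpha=c\,dl-l\,dc$ for a linear function $l$ independent of $c$, and $d(c\alpha)=3c\,dc\wedge dl\ne0$. Hence $c=0$.

The remaining terms are co-closed, so
\[
\big((n+2)|\alpha|^2+\mathrm{const}\big)Q\theta+2Q^3\theta=0.
\]
Since $Q^2$ has finitely many eigenvalues, $|\alpha|$ is a positive constant. In particular $n$ is even.

Now repeated use of \eqref{iter} shows that $u$ and $G$ decay faster than any power. We have
\[
\partial_t\big(\rho^{n-2}(1-V^2)\big)=-\tfrac2{n-1}\rho^sVG.
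\]
So, up to rapidly decaying errors, $V^2=1-2m_0\rho^{2-n}$ and $\rho^{3n/2-2}V_t=2sm_0$ for a constant $m_0$. To the same accuracy, \eqref{lap} becomes $2sm_0|\alpha|^2\partial_t\rho^{-n}=0$. Hence $m_0=0$, and $\Ric=\nabla^2V/V$ decays rapidly. Then $m=0$ by the formula for the mass in terms of the Ricci tensor \cite{MT}. This contradicts the hypothesis that $m\ne0$ or $n$ is odd.

\emph{Step 4.} Since $\alpha=0$, \eqref{key} gives $W=\overline W(t)+c$ exactly. Equation \eqref{lap} becomes
\[
s\overline W'\Delta_\gamma\rho^{-1}=-\partial_t\Big(W\overline W''-\frac s{n-1}\overline W'^{\,2}\Big).
\]
The right side is affine in $c$, and $c$ is a first spherical harmonic. So $\rho^{-1}=(\overline W+c)^{-1/(n-1)}$ is affine in $c$, which forces $c=0$. Thus $g$ is spherically symmetric and scalar flat near infinity, so it is Schwarzschild there.\qed

\subsection{Proof of part (2)}

Now $A(M)=0$ and $m=-b^2/2<0$, and the end is Schwarzschild by part (1).

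Let $U\Subset M$ be connected and open, and let it contain the support of $\Delta v$. We claim that $DR_g^*$ has a nontrivial kernel on $U$. Otherwise $DR_g(C_c^\infty(U))$ is dense in $C_0(U)$. So for any $\delta>0$ we can take $\dot m=-1$ and find $\dot g\in C_c^\infty(U)$ with $|\mathcal R|<\delta$. For small $\eps$ and large $i$, the metric $g_{i,\eps}$ has scalar curvature at least $-2\delta\eps$ on $U$, and at least $0$ elsewhere.

Fix $\zeta\in C_c^\infty(M)$ with $\zeta\ge0$ and $\zeta=1$ on $U$. In the metric $g_{i,\eps}$, solve
\[
-\tfrac{4(n-1)}{n-2}\Delta z=3\delta\eps\zeta\ \text{ on }D_i,\qquad\partial_\nu z=0\ \text{ on }\Sigma_i,\qquad z\to0\ \text{ at infinity}.
\]
Then $0\le z\le C\delta\eps$, with $C$ independent of $i$ and $\delta$. Indeed, the maximum is attained on $\operatorname{supp}\zeta$, where it is controlled by the energy estimate and the Sobolev inequality on a fixed connected neighborhood of $\operatorname{supp}\zeta$ and the end.

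The metric $(1+z)^{4/(n-2)}g_{i,\eps}$ has nonnegative scalar curvature. Its mass is at most $m-\eps+C\delta\eps+o(1)$, and its boundary has $\mathcal C\le(1+C\delta\eps)b^2/2+o(1)$. For small $\delta$ this contradicts Lemma \ref{ext}, and the claim follows.

Thus $g$ is static vacuum near every point, and hence analytic \cite{Co,Ch}. The isometry of the end can be continued along every path in $M$, because the curvature of the Schwarzschild metric blows up at $r=0$. So $M$ is locally Schwarzschild. The area radius $r$ is determined by $|\Ric|$, so it is globally defined on $M$. The field $X=r^{1-n}\nabla r/|\nabla r|$ is divergence free.

Let $M_0$ be the open set of points whose outward $X$-trajectory reaches the end. The radius and the direction at infinity define an isometry from $M_0$ onto an open subset of the Schwarzschild manifold. It remains to show that both complements have measure zero.

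Choose exteriors $D_i'$ with $|\partial D_i'|\to0$. Their boundaries meet a vanishing fraction of the radial rays in the end. So $D_i'$ contains most of a fixed annulus, and the relative isoperimetric inequality gives $|K\setminus D_i'|\to0$ for every compact $K\subset M$.

Suppose that one of the complements has positive measure. Then there is a family of trajectories of positive $X$-flux, issuing from a compact set, along which $r$ is bounded below and which leave every $D_i'$. These are outward trajectories that miss the end, or inward trajectories that stop at a positive radius. All but a vanishing fraction of them cross $\partial D_i'$, at points where $|X|$ is uniformly bounded. Hence $|\partial D_i'|$ is bounded away from zero, a contradiction. This completes the proofs of Theorems \ref{main} and \ref{zas}.\qed

\end{document}
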